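\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\vol{\operatorname{vol}}

\begin{document}

\title[The Euler characteristic of cusped hyperbolic manifolds]{The Euler characteristic of cusped hyperbolic manifolds grows exponentially with the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By counting the horoballs that can come close to a point, the volume of a non-compact hyperbolic $n$-manifold is shown to exceed half the volume of the unit $n$-sphere by a factor exponential in $n$. Thus non-compact manifolds of Euler characteristic $\pm1$, which exist in dimensions $2$, $4$ and $6$, exist in no dimension $n\geq 700$. The same holds for closed manifolds containing an embedded totally geodesic hypersurface. No arithmeticity is assumed.
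\end{abstract}

\maketitle

\section{Introduction}

The question of how small a hyperbolic manifold can be goes back to Siegel \cite{Siegel}. Throughout, hyperbolic manifolds are connected, complete and of finite volume, but need not be orientable. Write $\beta_d$ for the volume of the unit ball in $\R^d$, and put
$$\sigma_n=\tfrac12\vol(S^n)=\pi\beta_{n-1}.$$
For even $n$ the Gauss--Bonnet Theorem (see \cite{KZ} for the non-compact case) says that
\begin{equation}\label{GB}
\vol(M)=|\chi(M)|\,\sigma_n .
\end{equation}
So the volume is at least $\sigma_n$, and one wants to know in which dimensions this value is reached.

In $2$ dimensions it is reached by the thrice-punctured sphere. In $3$ dimensions there is no such formula, and the smallest manifolds have been found by geometric arguments \cite{Adams,CM,GMM}. Manifolds with $|\chi|=1$ were constructed in dimension $4$ by Ratcliffe and Tschantz \cite{RT}, and in dimension $6$ by Everitt, Ratcliffe and Tschantz \cite{ERT1,ERT2}. These examples are non-compact and are glued from right-angled polytopes. Kolpakov \cite{Kolpakov} has shown that such polytopes run out after dimension $8$, but this rules out only one method of construction.

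In high dimensions the \emph{arithmetic} manifolds are known to be enormous: their minimal volume grows super-exponentially \cite{Bel04,BE12}. The same is conjectured for all hyperbolic manifolds \cite{BelICM}, and the bound $\sigma_n$ is believed to be far from sharp \cite[\S6]{BB}. However, the general estimates in the literature lie below $\sigma_n=n^{-(1/2+o(1))n}$. That of Adeboye and Wei \cite{AW} is much smaller, that of Kellerhals \cite{Kel} for non-compact manifolds is $n^{-(1+o(1))n}$ per cusp, and the embedded ball of Gendulphe \cite{Gen} has volume exponentially smaller than $\sigma_n$. None of them excludes non-compact manifolds with $|\chi|=1$ in any even dimension.

In this paper we exclude them in all large dimensions. Let $\tau_n$ be the kissing number of $\R^n$, and put
$$\kappa_n=\frac{2^{n-1}}{\pi(n-1)\,\tau_{n-1}\tau_n}.$$
We will see that $\kappa_n>19$ for all $n\geq700$, and that $\kappa_n\geq 2^{0.195n}$ for all large $n$.

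\begin{theorem}\label{cusps}
A non-compact hyperbolic $n$-manifold $M$ with $m$ cusps has
$$\vol(M)\geq m\,\kappa_n\sigma_n .$$
In particular $|\chi(M)|\geq m\kappa_n$ when $n$ is even, and there is no non-compact hyperbolic manifold with $|\chi|=1$ in any dimension $n\geq700$.
\end{theorem}

Combined with Wang's finiteness theorem \cite{Wang}, this shows that each integer is the Euler characteristic of only finitely many non-compact hyperbolic manifolds, taking all even dimensions $n\geq4$ together.

A totally geodesic hypersurface can play the part of a cusp.

\begin{theorem}\label{bdry}
Let $n\geq12$, and let $N$ be a hyperbolic $n$-manifold whose boundary is non-empty, totally geodesic and of finite volume. Then
$$\text{\rm(a)}\quad \vol(N)\geq\frac{2^{n-2}}{(n-1)\tau_n}\vol(\partial N),
\qquad\qquad
\text{\rm(b)}\quad \vol(N)\geq\tfrac12\kappa_n\sigma_n .$$
The bound {\rm(b)} also holds for every closed hyperbolic $n$-manifold that contains an embedded totally geodesic hypersurface.
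\end{theorem}

Miyamoto \cite{Miy} proved an inequality of the form (a), with a constant coming from a truncated regular simplex; see \cite{BB} for the comparison with other bounds. The constant in (a) is at least $2^{0.59n}$ for large $n$. Iterating it gives volumes that tend to infinity.

\begin{corollary}\label{flags}
Let $M_n\supset M_{n-1}\supset\cdots\supset M_{n-k}$ be hyperbolic manifolds, each a properly embedded totally geodesic hypersurface in the preceding one, and let $n$ be large. If $k=\lceil\log_2n\rceil$ then $\vol(M_n)\geq n^{n/12}$. If $k=n-11$ then $\vol(M_n)\geq2^{0.29n^2}$.
\end{corollary}

The method combines two known ideas. The first is to bound a volume by one packing problem in a cusp or boundary component and a second in $H^n$. It is due to Meyerhoff \cite{Mey}, Adams \cite{Adams} and Kellerhals \cite{Kel} for cusps, and to Kojima and Miyamoto \cite{KM,Miy} for boundaries. The second, used by Cohn and Zhao \cite{CZ} for ball packings, is to look at a packing from a random point and project it radially to a spherical code. Each of our two packing problems then costs a factor $\tau_n$, against a total gain of $2^n$. The theorems follow because $\tau_n$ grows strictly more slowly than $2^{n/2}$.

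These results fall short of the full conjecture in two ways. The growth of $|\chi|$ obtained in general is exponential rather than super-exponential, and closed manifolds without an embedded totally geodesic hypersurface are not covered.

\section{Kissing numbers}

The kissing number $\tau_d$ is the largest number of unit vectors in $\R^d$ with pairwise inner products at most $1/2$. Kabatiansky and Levenshtein \cite{KL} proved that $\tau_d\leq2^{(0.4014\ldots+o(1))d}$. Hence
\begin{equation}\label{KLb}
\tau_d\leq 2^{0.402d}\quad\text{for all large }d,
\end{equation}
and so $\kappa_n\geq2^{0.195n}$ for all large $n$.

For an explicit estimate we use the following case of Levenshtein's bound \cite{Lev79,Lev98}: \emph{if $d\geq3$ and the largest zero of the Gegenbauer polynomial $C_k^{(d/2)}$ is at least $1/2$, then $\tau_d\leq2\binom{d+k-1}{k}$.} (The choices $(d,k)=(8,3)$ and $(24,5)$ give the familiar $240$ and $196560$.)

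\begin{lemma}\label{explicit}
For all $d\geq3$ we have $\tau_d\leq2^{0.424d+45}$.
\end{lemma}

\begin{proof}
The zeros of $C_k^{(d/2)}$ are the eigenvalues of the symmetric tridiagonal $k\times k$ matrix with zero diagonal and positive off-diagonal entries $a_1,\dots,a_{k-1}$, where
$$a_j^2=\frac{j(j+d-1)}{(2j+d)(2j+d-2)}.$$
Put $D=d-1$ and $k=\lceil D/12\rceil+11$. For $j\geq D/12$ we have
$$4a_j^2\geq\frac{4j(j+D)}{(2j+D)^2}=1-\frac{D^2}{(2j+D)^2}\geq\frac{13}{49}.$$
So all the entries next to the diagonal in the last $12\times12$ block are at least $\sqrt{13}/14$. The adjacency matrix of a path with $12$ nodes has largest eigenvalue $2\cos(\pi/13)$. The largest zero is therefore at least
$$\tfrac{\sqrt{13}}{7}\cos\tfrac{\pi}{13}=0.5001\ldots>\tfrac12 .$$
By the binomial theorem $\binom{D+k}{k}(12/13)^D(1/13)^k\leq1$. As $k\leq D/12+12$, Levenshtein's bound gives
$$\tau_d\leq 2\cdot13^{12}\bigl(13^{13/12}/12\bigr)^{D}\leq2^{45.41+0.4239(d-1)}\leq2^{0.424d+45}.\qedhere$$
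\end{proof}

It follows that for $n\geq4$,
\begin{equation}\label{kappa}
\kappa_n\geq\frac{2^{0.152n-91}}{\pi n}.
\end{equation}
The right side is increasing for $n\geq10$ and exceeds $19$ at $n=700$. Some values are listed in Table 1.

We work in the hyperboloid model
$$H^d=\{x\in\R^{d+1}:\langle x,x\rangle=-1,\ x_{d+1}>0\},$$
where $\langle x,y\rangle=x_1y_1+\cdots+x_dy_d-x_{d+1}y_{d+1}$, and call $(0,\dots,0,1)$ its center.

Volumes will be estimated by unfolding. Suppose a discrete group $G$ of isometries acts freely on $X$ and permutes a countable indexed family of measurable sets $A_i$. Then
\begin{equation}\label{unfold}
\int_{X/G}\#\{i:y\in A_i\}\,dy=\sum_i\vol(A_i/G_i),
\end{equation}
where the sum is over representatives of the $G$-orbits of indices and $G_i$ is the stabilizer of $i$.

The next lemma is the argument of Cohn and Zhao \cite{CZ}, in the form that we need.

\begin{lemma}\label{orbit}
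Let $G$ be a discrete group of isometries acting freely on $X=\R^d$ or $H^d$. Let $c\in X$ and $r>0$.
\begin{enumerate}
\item[(i)] If $X=\R^d$ and distinct points of $Gc$ are at distance at least $r$, then $\vol(X/G)\geq\beta_dr^d/\tau_d$.
\item[(ii)] If $X=H^d$ and the distance $\delta$ between any two distinct points of $Gc$ satisfies $2\sinh(\delta/2)\geq r$, then $\vol(X/G)\geq\beta_dr^d/(\tau_d\sqrt{1+r^2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x,x'\in\R^d$ are non-zero with $|x|,|x'|\leq r\leq|x-x'|$, then the angle between them is at least $\pi/3$. So in case (i), the ball of radius $r$ about a point $y\notin Gc$ contains at most $\tau_d$ points of $Gc$. Apply \eqref{unfold} to the balls of radius $r$ about the points of $Gc$.

In case (ii), move $y\notin Gc$ to the center and give the point $(x,\sqrt{1+|x|^2})$ the coordinate $x\in\R^d$. The volume element is $dx/\sqrt{1+|x|^2}$, and
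$$4\sinh^2(\delta/2)=|x-x'|^2-\bigl(\sqrt{1+|x|^2}-\sqrt{1+|x'|^2}\bigr)^2\leq|x-x'|^2 .$$
So the hyperbolic ball $\{|x|\leq r\}$ about $y$ again contains at most $\tau_d$ points of $Gc$. Its volume is at least $\beta_dr^d/\sqrt{1+r^2}$, and we conclude as before.
\end{proof}

\section{Counting horoballs}

We now prove Theorem \ref{cusps}. Write $M=H^n/\Gamma$. Start with small disjoint horoball neighborhoods of the $m$ cusps, and enlarge them one at a time until each touches itself or another. They lift to a $\Gamma$-invariant family $\mathcal B$ of horoballs with disjoint interiors, in which every member is tangent to some other member.

Fix $B\in\mathcal B$, and pass to the upper half-space model with $B=\{x_n\geq1\}$. Its stabilizer $\Gamma_B$ acts on the boundary plane $\R^{n-1}$ by Euclidean isometries. The action is free, since an element fixing a point of $\R^{n-1}$ fixes the vertical line above it, and $\Gamma$ acts freely on $H^n$.

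A member of $\mathcal B$ tangent to $B$ is a Euclidean ball of diameter $1$ resting on some point $c\in\R^{n-1}$. Its $\Gamma_B$-translates have disjoint interiors, so distinct points of $\Gamma_Bc$ are at distance at least $1$. By Lemma \ref{orbit}(i),
$$\vol(\R^{n-1}/\Gamma_B)\geq\beta_{n-1}/\tau_{n-1}.$$
Let $B^+=\{x_n\geq1/2\}$ be the $\log2$-neighborhood of $B$. Then
\begin{equation}\label{plus}
\vol(B^+/\Gamma_B)=\vol(\R^{n-1}/\Gamma_B)\int_{1/2}^\infty\frac{dt}{t^n}\geq\frac{2^{n-1}\beta_{n-1}}{(n-1)\tau_{n-1}}.
\end{equation}

We claim that a point $y\in H^n$ lies in at most $\tau_n$ of the enlarged horoballs $B^+$. Return to the hyperboloid model, with $y$ at the center. Each horoball has the form $B=\{x:-\langle x,v\rangle\leq1\}$ for a unique null vector $v=a(\xi,1)$, where $a>0$ and $\xi$ is a unit vector in $\R^n$. In these terms $B^+=\{x:-\langle x,v\rangle\leq2\}$, so $y\in B^+$ if and only if $a\leq2$. Two horoballs have disjoint interiors if and only if
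$$-\langle v,v'\rangle=aa'(1-\xi\cdot\xi')\geq2 .$$
If $a,a'\leq2$, this forces $\xi\cdot\xi'\leq1/2$, which proves the claim.

The family $\mathcal B$ consists of $m$ orbits. So \eqref{unfold}, \eqref{plus} and the claim give
$$\tau_n\vol(M)\geq m\,\frac{2^{n-1}\beta_{n-1}}{(n-1)\tau_{n-1}},$$
that is, $\vol(M)\geq m\kappa_n\sigma_n$. The other assertions follow from \eqref{GB} and \eqref{kappa}. \qed

\section{Counting hyperplanes}

We turn to Theorem \ref{bdry}. The universal cover $\widetilde N$ is the complement in $H^n$ of a locally finite family of open half-spaces
$$H_e=\{x:\langle x,e\rangle>0\},\qquad\langle e,e\rangle=1,$$
with disjoint closures. The group $\Gamma=\pi_1N$ acts freely on $\widetilde N$ and permutes the vectors $e$. Let $P_e=\partial H_e$, and let $\ell\geq0$ be the infimum of the distances between distinct hyperplanes $P_e$. Then
\begin{equation}\label{sep}
\langle e,e'\rangle\leq-\cosh\ell\qquad(e\neq e').
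\end{equation}
Define $s>0$ by $\cosh s=2\cosh(\ell/2)$.

The $s$-neighborhoods of the hyperplanes will replace the horoballs $B^+$. The first step is the same as before.

\begin{lemma}\label{count}
A point $y\in\widetilde N$ lies within distance $s$ of at most $\tau_n$ of the hyperplanes $P_e$.
\end{lemma}

\begin{proof}
Put $y$ at the center. If $P_e$ is at distance $t$ from $y$, then $e=(\xi\cosh t,\sinh t)$ for a unit vector $\xi\in\R^n$. For two such hyperplanes with $t,t'\leq s$, \eqref{sep} gives
$$\xi\cdot\xi'\leq\tanh t\tanh t'-\frac{\cosh\ell}{\cosh t\cosh t'}\leq1-\frac{1+\cosh\ell}{\cosh^2s}=\frac12 .\qedhere$$
\end{proof}

There is a new difficulty, in that the neighborhood of one hyperplane may run out of $\widetilde N$ through another. We control this with the shadows of Basmajian \cite{Bas}.

Fix $P=P_{e_0}$, with stabilizer $\Gamma_P$, and let $\Sigma=P/\Gamma_P$ be the corresponding component of $\partial N$. Put $\nu=-e_0$. The inward normal ray from $p\in P$ is
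$$y(p,t)=p\cosh t+\nu\sinh t\qquad(t\geq0),$$
and in these coordinates the volume element is $\cosh^{n-1}t\,dp\,dt$.

\begin{lemma}\label{shadow}
Let $n\geq12$ and $0<t\leq s$. The points $p\in\Sigma$ with $y(p,t)\notin\widetilde N$ make up at most half of the volume of $\Sigma$.
\end{lemma}

\begin{proof}
If $s\leq\ell$ there are no such points, so suppose $s>\ell$. Then $2\cosh(\ell/2)>2\cosh^2(\ell/2)-1$. Hence $\cosh s<1+\sqrt3$ and $\tanh^2s<\sqrt3/2$.

For $e\neq e_0$, write $e=a\nu+w$ with $\langle w,\nu\rangle=0$. Then $a\geq1$ by \eqref{sep}, and $\langle w,w\rangle=1-a^2\leq0$. Also $\langle p,w\rangle=\langle p,e\rangle<0$ for $p\in P$. For $0<\lambda\leq1$ put
$$D_e(\lambda)=\{p\in P:-\langle p,w\rangle<\lambda a\}.$$
Then $y(p,t)\in H_e$ if and only if $p\in D_e(\tanh t)$. The ray from a point of $D_e(1)$ eventually stays in $H_e$, so the sets $D_e(1)$ are pairwise disjoint.

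Let $G_e$ be the stabilizer of $e$ in $\Gamma_P$. We claim that
\begin{equation}\label{scale}
\vol(D_e(\lambda)/G_e)\leq\lambda^{n-2}\vol(D_e(1)/G_e).
\end{equation}
If $a=1$, the sets $D_e(\lambda)$ are concentric horoballs in $P\cong H^{n-1}$, each preserved by $G_e$, and \eqref{scale} is an equality.

If $a>1$, put $C=a/\sqrt{a^2-1}$. Then $D_e(\lambda)$ is empty or is the ball about $w/\sqrt{a^2-1}$ whose radius has hyperbolic cosine $\lambda C$. The group $G_e$ fixes the center of this ball, so is trivial. When the ball is non-empty, its volume is $\vol(S^{n-2})$ times
\begin{align*}
\int_1^{\lambda C}(x^2-1)^{\frac{n-3}2}dx
&=\lambda\int_{1/\lambda}^{C}(\lambda^2x^2-1)^{\frac{n-3}2}dx\\
&\leq\lambda^{n-2}\int_1^C(x^2-1)^{\frac{n-3}2}dx .
\end{align*}
This proves \eqref{scale}.

Now sum \eqref{scale} over the $\Gamma_P$-orbits of vectors $e\neq e_0$, with $\lambda=\tanh t$. Since the $D_e(1)$ are disjoint, the points in question have volume at most $\tanh^{n-2}t\cdot\vol(\Sigma)$. Finally, $\tanh^{n-2}t\leq(\sqrt3/2)^5<1/2$.
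\end{proof}

\begin{proof}[Proof of Theorem \ref{bdry}]
Apply \eqref{unfold} to the intersections of $\widetilde N$ with the $s$-neighborhoods of the $P_e$. Lemmas \ref{count} and \ref{shadow} give
$$\tau_n\vol(N)\geq\tfrac12\vol(\partial N)\int_0^s\cosh^{n-1}t\,dt .$$
Writing $\cosh t=\sinh t+e^{-t}$ in one factor, and using $e^s>2$, we find
$$\int_0^s\cosh^{n-1}t\,dt\geq\frac{\cosh^{n-1}s-1}{n-1}+1-e^{-s}\geq\frac{\cosh^{n-1}s}{n-1}.$$
Therefore
\begin{equation}\label{collar}
\vol(N)\geq\frac{2^{n-2}\cosh^{n-1}(\ell/2)}{(n-1)\tau_n}\vol(\partial N),
\end{equation}
which implies (a).

If $N$ is not compact, (b) follows by applying Theorem \ref{cusps} to its double. If $N$ is compact, then $\ell$ is positive and is attained, say by $P$ and $P_e$. We may then write $e=\nu\cosh\ell+c\sinh\ell$ with $c\in P$. Let $1\neq\gamma\in\Gamma_P$, and let $\delta>0$ be the distance from $c$ to $\gamma c$. Since $\gamma e\neq e$, \eqref{sep} gives
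$$\langle e,\gamma e\rangle=\cosh^2\ell-\sinh^2\ell\,\cosh\delta\leq-\cosh\ell .$$
This rearranges to $\cosh\delta\geq\cosh\ell/(\cosh\ell-1)$, or $2\sinh(\delta/2)\geq1/\sinh(\ell/2)$. By Lemma \ref{orbit}(ii) with $r=1/\sinh(\ell/2)$,
$$\vol(\partial N)\geq\vol(\Sigma)\geq\frac{\beta_{n-1}}{\tau_{n-1}\sinh^{n-2}(\ell/2)\cosh(\ell/2)}.$$
Substituting in \eqref{collar}, we obtain
$$\vol(N)\geq\tfrac12\kappa_n\sigma_n\coth^{n-2}(\ell/2)\geq\tfrac12\kappa_n\sigma_n .$$
For a closed manifold, cut along the hypersurface and apply (b) to a component.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flags}]
Cutting $M_j$ along $M_{j-1}$ produces a boundary of volume $2\vol(M_{j-1})$. By Theorem \ref{bdry}(a), for $j\geq12$,
$$\vol(M_j)\geq\frac{2^{j-1}}{(j-1)\tau_j}\vol(M_{j-1}),$$
and by \eqref{KLb} the factor is at least $2^{0.59j}$ for large $j$.

If $k=n-11$, then $\vol(M_{12})\geq\frac12\kappa_{12}\sigma_{12}$ by Theorem \ref{bdry}(b). Multiplying the factors for $13\leq j\leq n$ gives $\log_2\vol(M_n)\geq0.295n^2-O(n)$.

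If $k=\lceil\log_2n\rceil$ and $n$ is large, then Theorem \ref{bdry}(b) gives $\vol(M_{n-k+1})\geq\sigma_{n-k+1}\geq n^{-n/2}$. Here we used $\beta_d\geq d^{-d/2}$, which follows by inscribing a cube in the unit ball. Hence
\begin{align*}
\log_2\vol(M_n)&\geq0.59(k-1)(n-k)-\tfrac12n\log_2n\\
&=(0.09-o(1))\,n\log_2n ,
\end{align*}
and $0.09>1/12$.
\end{proof}

The dimension $700$ is unlikely to be sharp, and any better estimate for kissing numbers can be substituted directly into $\kappa_n$.

Belolipetsky and Emery \cite{BE14} conjecture that for $n\neq3$ the smallest orientable hyperbolic $n$-manifold is non-compact. If so, Theorem \ref{cusps} would give $\vol(M)\geq\frac12\kappa_n\sigma_n$ for every hyperbolic manifold of dimension $n\geq4$. Unconditionally, a manifold of large dimension with $|\chi|=1$ would have to be closed and non-arithmetic, and could contain no embedded totally geodesic hypersurface. Whether such a manifold exists remains open.

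\begin{table}[h]
\begin{center}
\begin{tabular}{l|llll}
$n$&$700$&$800$&$1000$&$2000$\\ \hline
$|\chi|/m\ >$&$19$&$6\cdot10^{5}$&$7\cdot10^{14}$&$2\cdot10^{60}$
\end{tabular}
\end{center}
\caption{Lower bounds from \eqref{kappa} for a hyperbolic $n$-manifold with $m\geq1$ cusps}
\end{table}

\end{document}
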